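\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{filling}{Filling Theorem}
\newtheorem*{fact}{Fact}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Injectivity radius and homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed oriented $3$--manifold is shown to be smoothly homology cobordant to hyperbolic $3$--manifolds of arbitrarily large injectivity radius.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\mathbb{H}^3/\Gamma$ be a hyperbolic $3$--manifold. Its \emph{systole} is the length of its shortest closed geodesic; for closed $M$ this is twice the injectivity radius. Two closed oriented $3$--manifolds are \emph{homology cobordant} if they cobound a smooth compact oriented $4$--manifold into which each includes by an isomorphism on integral homology. A closed $M$ has finite covers of large systole, but in passing to them one loses control of homology. So one may suspect that a manifold which resembles $\mathbb{H}^3$ on a large scale near every point must be homologically special.

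Cooper asked whether such a manifold must have positive first Betti number \cite[Problem 3.58]{Ki}, and Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE} showed that it need not. Brock--Dunfield \cite{BD} prescribed the integral homology while making the injectivity radius large on most of the volume, and asked whether it can be large everywhere on an integral homology sphere. Homology cobordism is a far finer relation. Myers proved that each class contains a hyperbolic manifold \cite{My} (see also Ruberman \cite{Ru}), with no control of its injectivity radius. In the other direction, Lin--Lipnowski \cite{LL} and Lin \cite{Lin} bound homology cobordism invariants in terms of geometric data, including volume and injectivity radius.

\begin{ques}
Does a large injectivity radius, by itself, place any restriction on the homology cobordism class of a hyperbolic $3$--manifold?
\end{ques}

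We show that it does not.

\begin{thm}\label{main}
For every closed connected oriented $3$--manifold $N$ and every $R>0$, there is a closed hyperbolic $3$--manifold of injectivity radius greater than $R$ which is homology cobordant to $N$.
\end{thm}

Thus the injectivity radius does not constrain the cohomology ring, the linking form, the Rokhlin and Fr{\o}yshov invariants, or, by \cite{St}, the lower central quotients of the fundamental group. The homology spheres asked for in \cite{BD} occur in every class of the homology cobordism group, and in particular they can bound smooth homology balls.

The proof rests on a construction of homology cylinders, that is, compact $3$--manifolds with two boundary components, each including by a homology isomorphism. A \emph{Schottky manifold} is a convex cocompact hyperbolic handlebody of genus at least two. We say that it \emph{sits in $M$ with collar $w$} if the $w$--neighborhood of its convex core is isometrically embedded in $M$. When several do so, the neighborhoods are to be disjoint.

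\begin{thm}\label{cyl}
There is a constant $K$ with the following property. Let $H$ be a Schottky manifold of systole at least $L\geq1$, and let $w>0$. Then there is a hyperbolic integral homology sphere of systole at least $L/K$ in which two $K$--quasiconformal deformations of $H$ sit with collar $w$, with complement a homology cylinder.
\end{thm}

Our starting point is DeBlois's use of twisted doubles and cyclic covers to put totally geodesic surfaces in rational homology spheres \cite{De}. There the twisting is by an isometry. We need much more general twisting, and the main difficulty is to achieve it without creating short geodesics. Theorem \ref{cyl} is proved in Section \ref{sec2} and Theorem \ref{main} in Section \ref{sec3}. The last section lists some remaining questions.

\section{Theorem \ref{cyl}}\label{sec2}

Fix $H$, $L$ and $w$, and let $d$ be the genus of $H$. The letter $K$ denotes a universal constant, which we increase finitely many times. Put $\Lambda=\Z[t^{\pm1}]$, with involution $\bar t=t^{-1}$ and fixed ring $\Lambda_0$. Our spaces carry a homomorphism $\chi\colon\pi_1\to\Z$, and $\Ho_1(\,\cdot\,;\Lambda)$ is the homology of the associated cover. On a surface it has a skew-Hermitian intersection pairing $\pair{\cdot}{\cdot}$, linear in the first variable. A \emph{trivial handle} is a one-holed torus on which $\chi$ vanishes.

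Call a hyperbolic manifold \emph{$\chi$--thick} if $\chi$ is nonzero on every closed geodesic shorter than $L/K$. A $K$--quasiconformal deformation changes lengths by a factor of at most $K$, so it preserves this property. Short geodesics with $\chi\neq0$ will be unwrapped by a cyclic cover at the end. The construction runs as follows.
\[ M\xrightarrow{\ \text{refilling}\ }M_{\mathbf a}\xrightarrow{\ \text{twisted doubling}\ }M'\xrightarrow{\ \text{surgery}\ }M'(n)\xleftarrow{\ \text{cyclic cover}\ }\Sigma \]
We first build a handlebody $Y$ in which the homological effect of arbitrarily complicated surgeries can be reproduced $\chi$--thickly. We then place many copies of $Y$ in a closed $\chi$--thick manifold $M$. Operating on these copies gives $M_{\mathbf a}$, whose homology is carried by a single handlebody $B$. A twisted double $M'$ of the complement of $B$ has $\Ho_1(M';\Lambda)=0$, and the last two steps kill the remaining copy of $\Z$.

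\subsection*{Geometric tools}

We use the following combination of \cite{HK,BB,FPS}.

\begin{filling}
For $J>1$ and $\epsilon>0$ below the Margulis constant, there is $\eta>0$ as follows. Let $E$ be geometrically finite without rank one cusps, and fill some cusps along slopes whose normalized lengths satisfy $\sum\ell_i^{-2}<\eta$. The result is hyperbolic with the same conformal boundary, the cores are geodesics, and the complement of their $\epsilon$--thin tubes is $J$--bilipschitz to the complement of the $\epsilon$--thin parts of these cusps. The same comparison holds if $E$ is obtained by drilling a geodesic link of total length less than $\eta$.
\end{filling}

We always take $J\leq2$, and $\epsilon$ so small that no loop of length $4L$ joins the $\epsilon$--thin part to the Margulis thick part. Then a closed geodesic of length at most $L$ in either manifold, other than a multiple of a core, is homotopic in $E$ to a closed geodesic of the other which is at most twice as long.

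\begin{lem}\label{glue}
Fix a compact family of Schottky manifolds and numbers $m,\epsilon>0$. If $w'$ is large enough, the following hold whenever members of the family sit with collar $w'$ in a hyperbolic $3$--manifold $M$.

\emph{(a)} A closed geodesic of length at most $2L$ which lies in none of their cores is nontrivial in the quotient of $\pi_1M$ by their fundamental groups.

\emph{(b)} Let $M$ be closed, possibly disconnected. Cut along surfaces halfway out in the collars, discard the insides, and close up with convex cocompact manifolds having the same conformal boundaries. Suppose each ball of radius $r$ in the result meets at most $m(r+1)$ of these surfaces. Then the result has a hyperbolic metric which is $(1+\epsilon)$--bilipschitz to the given metrics on the pieces. Each of its closed geodesics of length at most $L$ is homotopic to one at most twice as long, either in an inserted manifold or in $M$ outside the collars.
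\end{lem}

\begin{proof}
In Epstein's coordinates (see \cite{KS}) a convex cocompact end has metric $dr^2+\frac14e^{2r}(g_0+O(e^{-2r}))$, where $g_0$ is the Poincar\'e metric on the conformal boundary. By the Kraus--Nehari bound, the error and its derivatives are controlled by the systole of $g_0$. So interpolating between two such metrics on $w'/2\leq r\leq w'/2+1$ changes the curvature by $O(e^{-w'})$, on a shell of volume $O(e^{w'})$ in the thick part.

For (a), interpolate to $dr^2+\frac14e^{2r}g_0$. Further in, replace $e^r/2$ by a convex function which vanishes at some $r_0$ and is linear near $r_0$, with slope so large that the link of the cone point has systole greater than $2\pi$. This cones off the handlebodies by a locally $\mathrm{CAT}(0)$ metric, as in \cite{FM}. The given geodesic misses the altered region, so it remains essential.

For (b), we use Hamenst\"adt--J\"ackel \cite[Theorem 2]{HJ}. Let $g$ be a metric on a closed $3$--manifold which is hyperbolic on the thin part and has bounded $\nabla\mathrm{Ric}$. Suppose its curvature is within a small $\delta$ of $-1$, and that for all $x$
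\[ e^{\frac54d(x,\mathrm{thick})}\int e^{-\frac74d(x,y)}\,|\mathrm{Ric}+2g|^2\,dy\leq\delta^2. \]
Then $g$ is $O(\delta^{1/2})$--close in $C^2$ to a hyperbolic metric, with constants independent of the manifold. For our interpolated metric the left side is $O(me^{-w'})$. The last assertion holds because a short loop lies either within a collar region or far from all the shells.
\end{proof}

\begin{fact}
Given $D$, for every sufficiently large $\ell$ there is a compact oriented hyperbolic surface with one geodesic boundary component, of length $\ell$, whose closed geodesics and essential arcs all have length at least $D$.
\end{fact}

Indeed, the most symmetric one-holed torus with boundary length $\ell$ has large systole. Surround it, far out in its funnel, by a right-angled polygon with many equal sides, and take the resulting reflection orbifold. Short geodesics are nontrivial in the Coxeter group of the polygon, which is residually finite. So the torus lifts to a closed orientable cover of systole at least $D$, and we take the complement of one lift.

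\subsection*{Twisting a handlebody}

\begin{lem}\label{inner}
For each large prime $q$ there are a compact surface $Z$ with $\chi$ onto, a Fuchsian Schottky structure on $Z\times I$, classes $e,x,y\in\Ho_1(Z;\Lambda)$ and a power $\nu$ of $q$ with the following properties.

\emph{(a)} The classes $e,x,y$ are isotropic, $\pair ex=0$, and $\pair xy$ is a power of $q$.

\emph{(b)} For each $\beta\in\Lambda$ there is a homeomorphism $f_\beta$ of $Z$, fixing $\partial Z$ and preserving $\chi$, with $f_\beta(e)=e+\nu\beta x$.

\emph{(c)} For $f=1$ or $f=f_\beta^{\pm1}$, the Schottky manifold obtained by re-marking the conformal boundary by $f$ on $Z\times\{1\}$ is $\chi$--thick.
\end{lem}

\begin{proof}
Let $Z_0$ have genus three and two boundary components. Choose a class $\chi_0$, with variable $t_0$, which is $\pm1$ on the boundary components and has two disjoint trivial handles. Let $e_0$ be a curve in the first handle and $x_0,y_0$ dual curves in the second. A handle slide $s$ sends $e_0$ to $e_0+x_0$ and fixes $x_0$. Pushing the second handle around a loop gives a map $s'$ which multiplies $x_0$ by $t_0$ and fixes $e_0$. So for each $b\in\Z[t_0^{\pm1}]$, some word in $s^{\pm1},s'^{\pm1}$ fixes $x_0$ and sends $e_0$ to $e_0+bx_0$.

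Twists about boundaries of trivial handles act trivially on both ordinary and twisted homology, and they generate a group containing independent pseudo-Anosov maps. Choose one whose attracting lamination is not taken to its repelling lamination by any of our four letters, and insert a fixed high power of it before each letter. The resulting words $f$ and their powers trace uniform quasigeodesics in the curve complex, so they have uniformly bounded subsurface projections. Fix a cusped structure $X$ on $Z_0$. By \cite{Mi,BCM}, the convex cores of the quasi-Fuchsian manifolds $Q(X,fX)$ are uniformly bilipschitz to stacks of finitely many kinds of blocks. Hence their closed geodesics of length at most any given $L'$ fall into finitely many mapping class group orbits.

Normalize a cusp of $Q(X,fX)$ to be $z\mapsto z+1$, and take the narrowest horizontal strip containing the limit set. Adjoin a translation which carries this strip to a distance $D$ above itself. Do this at both cusps and fill along the new translations. For $D$ large, independently of $f$, Maskit combination and the Filling Theorem give a Schottky structure on $Z_0\times I$. Its geodesics of length at most $L'/2$ are multiples of boundary curves or belong to the orbits above. Its conformal boundary is the plumbing of $X$ to $fX$ in the coordinates $e^{2\pi iz}$, measured from the edges of the strips. By Koebe's theorems these coordinates are uniformly comparable to fixed ones. So, for suitable real parts of the translations, it is $K_0$--quasiconformal to the conformal boundary for $f=1$, re-marked by $f$, where $K_0$ is independent of $f$, $D$ and $L'$. For $f=1$ we make the construction symmetric, so that the result is Fuchsian. Set $L'=2K_0L$.

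Write $\pi=\pi_1Z_0$, with lower central series $\gamma_c\pi$. For large $c$ and then large $q$, our finitely many orbits are nontrivial in the characteristic quotient $Q=\pi/(\gamma_c\pi)\pi^q$. Let $Z$ be the associated cover, with $\chi=\chi_0/q$ and $t=t_0^q$. Let $e,x,y$ be the transfers of $e_0,x_0,y_0$ between the infinite cyclic covers. This gives (a). Our words act on ordinary homology as powers of the unipotent $s$. They therefore act on $Q$, and on the $Q$--cover of an arc joining the boundary components, through a $q$--group. If $\nu$ is its exponent, their $\nu$th powers lift to homeomorphisms fixing $\partial Z$. Taking $b=\beta(t_0^q)$ gives (b), and (c) holds by the choice of $Q$.
\end{proof}

Let $Z^1,Z^2$ be the surfaces for two different primes. Use the Fact to choose a surface $B_0$ whose Fuchsian Schottky manifold $B=B_0\times I$ has genus at least $2d+5$, and such that $B$ and its conformal boundary $T$ have systole at least $L$. (The surface $T$ is the double of $B_0$ with a flat cylinder of height $\pi$ inserted, so it is $K$--quasiconformal to the double.) Let $\chi$ on $B$ be dual to a nonseparating disk, with boundary $\mu$.

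Removing a disk from $T$ leaves a boundary sum $T^\circ=T_1\natural T_0$. Here $T_0$ is a sum of trivial handles, and $T_1$ is a one-holed torus which is cut off by a disk in $B$ and contains $\mu$ and a dual curve $\alpha$ with $\chi(\alpha)=1$. Let $W_0$ be a sum of three trivial handles, let $v$ be a nonseparating curve in the first, and put
\[ W=Z^1\natural Z^2\natural T^\circ\natural W_0. \]
For orthogonal isotropic classes $x,y\in\Ho_1(W;\Lambda)$ and $a\in\Lambda_0$, define
\[ \tau(x,a)\colon z\mapsto z+a\pair zxx,\qquad E(x,y)\colon z\mapsto z+\pair zxy+\pair zyx. \]
A homeomorphism of $W$ \emph{induces} such a transformation if it has a lift to the cyclic cover which fixes the boundary and acts by this formula on arcs as well as cycles. By Mayer--Vietoris, the effect on $\Ho_1(\,\cdot\,;\Lambda)$ of regluing a $3$--manifold along $W$ depends only on the formula.

Call a family of transformations \emph{available} if there is one finite list $\iota_1,\dots,\iota_m$ of $\chi$--preserving homeomorphisms of $W$ such that every member is induced by a product $\prod\iota_jf_j\iota_j^{-1}$. Each $f_j$ is to be the identity, or some $f_\beta^{\pm1}$ on $Z^1$ or $Z^2$. Availability is preserved by products, by inverses, and by conjugation by a fixed $\chi$--preserving homeomorphism, hence also by commutators with one.

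\begin{lem}\label{avail}
The family of all $\tau(v,a)$ with $a\in\Lambda_0$ is available. So is the family of all $\tau(x,1)$ with $x\in\Ho_1(T_0;\Lambda)$ isotropic.
\end{lem}

\begin{proof}
Let $b,b'$ be nonseparating curves in distinct handles of $T_0\natural W_0$. Pushing one foot of the first handle around a loop in $Z^i$ representing $e$ induces $u=E(b,e)\tau(b,c)$ for some $c$. Then $[f_\beta,u]=E(b,\nu\beta x)$. Likewise some homeomorphism induces $E(b',y)\tau(b',c')$, which sends $x$ to $x+\pair xyb'$. Its commutator with $E(b,\nu\beta x)$ is $E(b,\nu\pair xy\beta b')$. Combining the two primes, we find that $\{E(b,\beta b'):\beta\in\Lambda\}$ is available.

Now let $b_1,b_2$ lie in distinct trivial handles, and let $x$ be an isotropic class supported off these handles. For $b=b_1$, $b_2$ or $b_1+b_2$, choose a curve $b^*$ in these handles with $\pair b{b^*}=1$. Then
\[ C(b)=[E(b^*,x),\tau(b,1)]=\tau(b+x,1)\tau(b,1)^{-1}, \]
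and expanding the formulas gives $C(b_1)C(b_2)C(b_1+b_2)^{-1}=\tau(x,1)$. With $x=\beta v$, this makes $\tau(v,\beta\bar\beta)$ available. Each $a\in\Lambda_0$ has the form $\beta+\bar\beta+\delta$ with $\delta\in\{0,1\}$, so
\[ a=(\beta+1)(\bar\beta+1)-\beta\bar\beta-(1-\delta)^2. \]
This proves the first claim. For isotropic $x=\sum\beta_iz_i$, written in a geometric basis of $T_0$, the map $E(b^*,x)$ is the product of the $E(b^*,\beta_iz_i)$ and some $\tau(b^*,c)$. It is therefore available, and the same identity proves the second claim.
\end{proof}

\subsection*{The handlebody $Y$}

Fix a list $\iota_1,\dots,\iota_m$ as follows. The first three are supported in $T_1$ and take $\alpha$ to $\alpha$, $\alpha+\mu$ and $\alpha$. The others serve for the family $\tau(v,a)$, and for products of $\mathrm{genus}(T)-1$ of the maps $\tau(x,1)$ and the inverses of these products.

Attach $W\times[0,m+1]$ to $B$ along $T^\circ\times\{0\}$, and take the boundary sum with two copies $H_1,H_2$ of $H$, on which $\chi=0$. The result, possibly with extra $1$--handles, is the \emph{model}. Its \emph{marked parts} are $B$, $H_1$, $H_2$, and neighborhoods of $\iota_j(Z^1)$, $\iota_j(Z^2)$ and $\alpha_j=\iota_j(\alpha)$ at each level $j$. Refilling the handlebodies $\iota_j(Z^i)\times I$ as in Lemma \ref{inner}(c) reglues the model along $W$ by $\prod\iota_jf_j\iota_j^{-1}$.

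An \emph{exchange} replaces a handlebody by another with the same boundary and the same kernel in the first homology of the boundary (compare \cite{Les}). We require that $\chi$ vanish on it and that it miss the marked parts. By Mayer--Vietoris, an exchange does not change the first homology of any cover which is trivial over it. This remains true when marked parts are removed or refilled, so homology may always be computed in the model.

\begin{lem}\label{Y}
For any $w',\eta>0$, a model can be turned by exchanges into a $\chi$--thick Schottky manifold $Y$ with these properties. The marked handlebodies sit in $Y$ with their given structures and collar $w'$. The $\alpha_j$ are geodesics of length $\eta$ outside these collars, and every geodesic shorter than $L$ lies in a marked part.

Moreover $Y=F\times I$, where $F$ has one boundary component. It contains $W_0$, the cores of $H_1$ and $H_2$ lie in $2d$ further disjoint trivial handles, and $\pi_1B$ is a free factor of the remaining part.
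\end{lem}

The exchanges replace disks by gropes \cite{FQ}. Nearly geodesic $2$--complexes were used to prescribe homology by Sun \cite{Su}.

\begin{proof}
Give $W$ a hyperbolic structure by Klein combination of the Fuchsian groups of $Z^1$ and $Z^2$, a translation of length $\eta$ along $\alpha$, and further generators. Place these so that the lifts of $Z^1$, $Z^2$ and $\alpha$ are very far apart and contain all geodesics shorter than $L$. Let $W_j$ be $W$ with this structure transported by $\iota_j$, and call $B_0,W_1,\dots,W_m$ the \emph{plates}.

Join the top of $W_j$ to the bottom of $W_{j+1}$ by the product of an interval with a trivalent spine of $W$. Likewise join the bottom of $W_1$ to $B_0$ along a spine of $T^\circ$. This spine consists of a spine of $B_0$ drawn on both sides, with one vertex on $\partial B_0$, and an edge joining the two copies of that vertex. A regular neighborhood of this complex is the model without $H_1$ and $H_2$.

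Draw the graphs on the plates by polygonal arcs meeting at angles $2\pi/3$; the extra edge on $B_0$ is represented by the outward normal ray. After cutting off each corner by an isosceles triangle, the corners along each edge come in consecutive pairs with equal angles. Join the two corners of each pair, and each pair of corresponding trivalent vertices, by a segment of length $D$ perpendicular to the plates. The segments divide the rectangles $(\text{edge})\times I$ into disks. For large $D$, the boundary of each disk develops to a convex right-angled polygonal line in a plane, invariant under a long translation. Replace the disk by a \emph{fin}: the annulus between this line and the axis, together with a surface from the Fact whose arcs and closed geodesics have lengths tending to infinity with $D$. The angles agree at the two ends of each segment, so the resulting complex $\cX$ has a developing map to $\mathbb{H}^3$ which is totally geodesic on plates and fins.

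As $D\to\infty$, larger and larger balls in the universal cover of $\cX$ are modeled on a plate together with the perpendicular half-strips over its graphs. These finitely many models are embedded, and quasi-isometrically embedded, in $\mathbb{H}^3$. By the local-to-global principle for quasigeodesics, for large $D$ the developing map is an injective quasi-isometric embedding. Distinct plates are then far apart, and every geodesic shorter than $L$ lies in a plate.

Now repeat the construction. On each fin draw a polygonal symplectic basis $u_i,u_i'$ far from the boundary, with the $u_i$ on one side and the $u_i'$ on the other. Pair their corners using much longer segments and attach new fins, so that each curve bounds a surface, its \emph{cap}. A geodesic from one of these curves to any other fin or plate is long and leaves almost tangent to the fin. So the perpendicular half-strips over the curves are far from the other fins, plates and their strips, and the argument applies again with $\cX$ in place of the plates. Finally add $H_1$ and $H_2$ by a distant Klein combination. The quotient is a $\chi$--thick convex cocompact manifold $Y$.

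The plate $W_m$ collapses onto its graph. The adjacent fins and then their caps collapse onto graphs, and we continue downward until only $W_0$ and $B_0$ remain, joined by a graph. So $Y$ is a handlebody having $W_0\times I$, $B$, $H_1$ and $H_2$ as boundary summands. After adding some distant generators it has the stated product structure.

Let $U$ be a neighborhood of the interior part of a fin together with its caps. It meets the rest of $Y$ in an annulus. Each of the two remaining parts of $\partial U$ is a planar surface closed up by two parallel copies of each cap on that side, and $\Ho_1(U)$ is the sum of the homologies of the caps. So $U$ can be exchanged for a thickened disk with the handlebodies $(\text{cap})\times I$ summed onto its two faces. Doing this for every fin recovers the model.
\end{proof}

We fix $Y$ as follows. Choose $\epsilon$ small and $w_1$ large, so that a $(1+\epsilon)^3$--bilipschitz image of a $K$--quasiconformal deformation of $H$ with collar $w_1$ yields a $2K$--quasiconformal deformation with collar $w$. This is possible by quasiconformal stability and compactness. Enlarge $w_1$ so that Lemma \ref{glue}(b) applies, with this $\epsilon$ and with $100m$ for $m$, to the $K$--quasiconformal deformations of $B$ and the $Z^i\times I$. Then choose $Y$ so that in all its $K$--quasiconformal deformations the marked handlebodies have collar $w_1$, and the $\alpha_j$ are much shorter than the Filling Theorem requires for $J=1+\epsilon$.

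\subsection*{The ambient manifold}

Given pants decompositions $A,A'$ of a closed surface $S$, cut $S\times I$ along their common curves. By Thurston's hyperbolization theorem, each piece not lying over a pair of pants has a structure in which the cut curves, the curves of $A$ on the bottom and those of $A'$ on the top are parabolic. Its convex core, a \emph{block}, is bounded by totally geodesic thrice-punctured spheres. The next lemma combines the circle packing method of \cite{Br,PS} with the role of Hamiltonian cycles in \cite{LLM}.

\begin{lem}\label{freeze}
For any $w'$ there is a surface $S$ of arbitrarily large genus, containing $F$ and a disjoint mirror image $\bar F$, with pants decompositions $A,A'$ as follows. A $K$--quasiconformal deformation of $Y$ and its mirror image sit with collar $w'$ in the block between $A$ and $A'$, as $F\times I$ and $\bar F\times I$. Every curve of $A\cup A'$ is nonzero in $\Ho_1(S)/\Ho_1(F\cup\bar F)$.
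\end{lem}

\begin{proof}
Take a very fine triangulation of the conformal boundary of $Y$ which has degree at most $K$ and is $K$--quasiconformal to an equilateral one. Choose a subgraph containing every vertex whose regular neighborhood is isotopic to $F\times\{1\}$. The boundary of this neighborhood passes once through each corner of each triangle. Form a new triangulation $\Delta$ whose vertices are the corners, by joining those adjacent around a triangle or a vertex and adding diagonals. Then $\Delta$ has the same bounds, and it has a Hamiltonian cycle isotopic to $\partial F$, of even length $2k$.

Regard the other edges of $\Delta$ as arcs on the top and bottom of $F\times I$. Double $F$ along $2k$ arcs of its boundary, one at each vertex. The top and bottom arcs double to two pants decompositions, with no common curve since $\Delta$ is simplicial. Glue the $2k$ boundary circles $c_i$ in antipodal pairs to get $S$, and add the glued circles to get $A$ and $A'$. Modulo $\Ho_1(F\cup\bar F)$, the only relations among the $c_i$ are $c_{i+k}=-c_i$. Each curve of $A\cup A'$ is a sum of the $c_i$ over a proper cyclic interval, so it is nonzero.

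By rigidity the block has a reflection. Half of it is a right-angled ideal polyhedral structure on $F\times I$, with a face for each vertex and each triangle of $\Delta$. Its group defines a Schottky manifold $Y'$ whose conformal boundary has a circle packing with nerve $\Delta$. Send a point of tangency to infinity, so that two circles become lines at distance one. The other neighbors of either line form a chain of at most $K$ circles of diameter at most one. So the cross-ratios of adjacent interstices are bounded, and each circle with its neighbors lies in a compact set of configurations up to M\"obius transformations. Hence the conformal boundary of $Y'$ is $K$--quasiconformal to the equilateral $\Delta$, and so to that of $Y$. By equicontinuity of $K$--quasiconformal maps, the circles are small in the Poincar\'e metric when $\Delta$ is fine. The faces are then far from the convex core.
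\end{proof}

\begin{lem}\label{ambient}
There is $g\geq2d+3$ such that for every $s$ there is a closed $\chi$--thick hyperbolic manifold $M$ with a Heegaard splitting $V_-\cup(\tilde S\times I)\cup V_+$ of genus $g$, as follows.

\emph{(a)} There are $K$--quasiconformal deformations $Y_1,Y_2,\dots$ of $(Y,\chi)$ sitting in $M$ with collar $w_1$, as copies of $F\times I$ at successive levels. Consecutive copies are separated by a slab of width at least one.

\emph{(b)} They are grouped into $s$ consecutive \emph{batches}. Let $\cH=\Ho_1(\tilde S;\Lambda)$, and let $v_j\in\cH$ be the class of $v$ in $Y_j$. Let $\Lambda\to k$ be a homomorphism to a field, and let $\xi,\xi'\colon\cH\to k$ be nonzero, respectively linear and antilinear. Then each batch contains a $Y_j$ with $\xi(v_j)\xi'(v_j)\neq0$.
\end{lem}

\begin{proof}
We build a Heegaard splitting along the surface $S$ of Lemma \ref{freeze} and pass to a nilpotent cover. The cover must be chosen before the gluing map, and this is the reason for the first three steps. As in \cite{BD}, geometry is controlled by cancelling high twists along pants decompositions. In this proof ``short'' means of length at most $L$, and $\pi=\pi_1S$.

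\smallskip
\emph{Step 1: chains.} Draw $S$ as a row of handles. Fix a pants decomposition $P$ by nonseparating curves which is periodic away from the ends of the row. Call a curve, subsurface or mapping class \emph{local} if it is supported on boundedly many consecutive handles, and is of one of finitely many types independent of $S$.

A \emph{chain} is a sequence of pants decompositions from $P$ to $uP$, together with the mapping class $u$. Chains are concatenated in the obvious way. Placing the decompositions at successive levels, and identifying curves common to consecutive ones, gives a link in $S\times I$ whose complement is a union of blocks. We assign an integer $n$ to each component and perform $1/n$ surgery on it. The result is again $S\times I$, with a \emph{monodromy} obtained from $u$ by inserting twists.

A \emph{Torelli step} passes from a decomposition to its image under an element $\kappa$ of the Torelli group which fixes the curves they share. Giving it \emph{exponent} $n$ means adding $n$ twists on the curves which it removes and $-n$ on their images. This does not affect the action of the monodromy on $\Ho_1(S)$.

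Choose local unions of pants, of genus at least two, so that each curve of $P$ is interior to at least two of them. Divide them into boundedly many families with disjoint interiors. For the $i$th family take a Torelli step of exponent $in$ which changes all interior curves by local mapping classes. The concatenation $\lambda$ of these steps is a \emph{round}. For each Lickorish curve $e$ choose a local $u_e$ with $e\in u_eP$. Let $\lambda(e,i)$ be the chain $\lambda u_e\lambda u_e^{-1}\lambda$ with $i$ extra twists on $e$. Deleting the rounds from its monodromy leaves the $i$th power of the twist about $e$. In any concatenation of these chains with $|i|\leq1$, each link component has at least $n-1$ twists in absolute value.

Form a finite set $\cT$ of chains with Torelli monodromy as follows. Write each of Johnson's generators \cite{Jo} as a word in Lickorish twists. Include the corresponding concatenation of chains $\lambda(e,\pm1)$, together with its variants in which one round is doubled. Comparing variants produces the relevant conjugates of the monodromy of $\lambda$, so the monodromies of $\cT$ generate the Torelli group. Include $\lambda$ also. Finally, let $x$ range over the vectors of a symplectic basis and their pairwise sums, and include a conjugate of $\lambda(e,0)$ in which $e$ has class $x$.

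For an odd prime $q$, adding $\pm q$ twists on this last curve gives the \emph{level $q$ chains}. They generate the level $q$ congruence subgroup of $\Sp(\Ho_1(S))$. Indeed they generate the $q$th powers of the root elements, hence a subgroup of finite index \cite{Ti}, which is a congruence subgroup \cite{Me}. It is dense away from $q$, and at $q$ the squares of the vectors $x$ span the Lie algebra modulo $q$.

\smallskip
\emph{Step 2: generic states.} Chains made from $\cT$ involve finitely many isometry types of blocks, independently of $S$. A short closed geodesic in the link complement goes only a bounded distance into the cusps, so it meets boundedly many blocks. Every pair of pants is changed in each round, so these blocks lie in boundedly many consecutive steps and handles. For $n$ large, the Filling Theorem (applied to doubles of bounded subchains) shows that the geodesic is nontrivial after surgery. In the marking at the start of the first member of $\cT$ that it meets, it therefore represents one of finitely many nontrivial classes $c\in\pi$. Each is carried by a mapping class into at most $r_0$ consecutive handles, where $r_0$ depends only on $L$. Put $r=2r_0+2$, and take $S$ of much larger genus.

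A \emph{state} is a pair $\rho\colon\pi\to F_r$, $\chi\colon\pi\to\Z$ of the following form in some geometric basis $a_i,b_i$. The map $\rho$ sends $a_1,\dots,a_r$ to the free generators and kills the others, and $\chi$ is $1$ on $a_{r+1}$ and $0$ on the others. The states form one $\Mod(S)$--orbit. The induced maps $\rho_*$ on homology are exactly the surjections which kill the symplectic class.

Suppose $c$ lies in $r_0$ consecutive handles. It is a word in their $a_i,b_i$ and in the boundary $\delta$ of the smaller complementary piece, if there is one. Give these letters weights $1,1,2$. The leading term of $c$ is a nonzero Lie polynomial, of some weight $j$. For any homomorphism $\rho$, the class $p_c(\rho_*)$ of $\rho(c)$ in $\gamma_j/\gamma_{j+1}$ is a polynomial function of $\rho_*$ alone. It does not vanish on all states. To see this, send the $a_i,b_i$ and one handle bounded by $\delta$ to independent variables, and use the larger piece to cancel the symplectic class. The images of $a_i,b_i,\delta$ then generate a Lie algebra freely. By Zariski density of the integral symplectic group, we may fix a state $(\rho,\chi)$ with every $p_c(\rho_*)\neq0$, and with $\chi\neq0$ on all curves of the chains in $\cT$.

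We also need that, given finitely many nontrivial elements of $\pi$, some Torelli translate of $\rho$ kills none of them. Let $V$ be the handlebody in which the $b_i$ bound, written as a product over a surface with one or two boundary components. A high twist along this boundary (in opposite senses, if there are two) is in the Torelli group, and makes the elements nontrivial in $\pi_1V$ by Baumslag's lemma \cite{Bau}. Then multiply each $a_i$, $i>r$, by a long generic element of the commutator subgroup of $\langle a_1,\dots,a_r\rangle$. This automorphism is induced by a homeomorphism of $V$, which can be corrected by meridian twists to lie in the Torelli group.

\smallskip
\emph{Step 3: special chains.} Choose $j_0$ so that no path of length $10L$ crosses $j_0$ rounds, even if travel in the cusps is not counted. We took $n$ large, so we may assume that any $2j_0$ rounds contribute much less than $\eta$ in the Filling Theorem. Each chain below is padded at its open ends by $j_0$ rounds. Its other steps are flanked by Torelli steps which change every curve and have exponents as large as we wish.

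\begin{itemize}
\item The two \emph{end chains} attach the handlebody $V$, with a Torelli translate of $P$ far from its disk set as parabolic locus.
\item The stabilizer of $(\rho,\chi)$ has finitely generated symplectic image, since this is an extension of a smaller symplectic group by a finitely generated nilpotent group. We take a chain for each element of a finite symmetric subset of the stabilizer which generates this image.
\item Extend $\chi$ from $F\cup\bar F$ over $S$ so that it is nonzero on the curves of $A\cup A'$. Complete it to a state in which $\rho$ kills $F\cup\bar F$, and identify that state with ours by a homeomorphism. The \emph{$Y$--chain} runs from $P$ to $A$, then to $A'$, and back to $P$.
\end{itemize}

By the Filling Theorem, the finitely many short geodesics of a special chain are nontrivial after surgery, in $\pi_1V$ for an end chain and in $\pi$ for the others. For the $Y$--chain more is true. Filling the padding does not alter the block containing $Y$, and the other fillings alter it arbitrarily little. So by Lemma \ref{glue}(a), the short geodesics outside $Y$ and its mirror image are nontrivial in the closed surface group obtained by collapsing $F$ and $\bar F$. Apply the end of Step 2 to $V$, to $S$ or to this collapsed surface. Each special chain then has an \emph{assigned state} in the Torelli orbit of $(\rho,\chi)$ whose first component kills none of these geodesics. It extends over $V$, or kills $F\cup\bar F$, where appropriate. Rename the assigned state of the $Y$--chain $(\rho,\chi)$.

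Let $G=F_r/(\gamma_cF_r)F_r^q$. Take $c$ and then the prime $q$ so large that all these elements survive in $G$, and that the $p_c(\rho_*)$ and the values of $\chi$ on link components are nonzero modulo $q$.

A concatenation of our chains, starting with an end chain, is \emph{good} if at each special chain the current map to $G$ is the assigned one, and at end chains and $Y$--chains $\chi$ is also the assigned class. A $q$th power of a twist acts trivially on maps to $G$. So the current map to $G$ always lies in one Torelli orbit, and $\rho_*$ and $\chi$ are constant modulo $q$. It follows that in a good concatenation $\chi$ is nonzero on the link components, and every short geodesic outside the copies of $Y$ and their mirror images is nontrivial in $G$.

Let $\Omega$ be generated by the stabilizer of $(\rho,\chi)$ and the level $q$ subgroup of $\Mod(S)$. \emph{A good concatenation can be extended so that its monodromy agrees with any given $\psi\in\Omega$, both on $\Ho_1(S)$ and in any given finite quotient of $\Mod(S)$.} Indeed the stabilizer chains and level $q$ chains produce the action on homology. Positive words in $\cT$ cover the image of the Torelli group in any finite quotient, and we use them to reach each assigned state and to make the final correction.

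Increasing exponents by suitably divisible amounts changes none of this. So, as each portion is appended, we can make its slopes so long that $\sum\ell_i^{-2}$ stays below any prescribed bound. Any good concatenation can be closed up with the second end chain. By the Filling Theorem the closed manifold is hyperbolic, and its $G$--cover $M$ is $\chi$--thick. Choosing one lift of $Y$ for each $Y$--chain gives (a), with the padding supplying the slabs. The genus $g$ depends only on $S$ and $G$.

\smallskip
\emph{Step 4: batches.} Let $\xi,\xi'$ be as in (b), with $k$ finite. Regard them as homomorphisms on the kernel $\pi'$ of $\pi\to G\times\Z$. We claim that for some $\psi\in\Omega$ preserving the map to $G\times\Z$, both are nonzero on a conjugate of $\psi(v)$. We pull $\xi,\xi'$ back by such maps, using two handles $(a_1,b_1)$, $(a_2,b_2)$ of $W_0$, the first of which contains $v$.

If $\xi$ vanishes on all conjugates of the first handle, choose $x\in\pi'$ in its complement with $\xi(x)\neq0$, and push one foot of the handle around $x$. Modulo conjugates of $b_1$, this is the map $a_1\mapsto a_1x$. It lies in $\Omega$, because $x$ is homologous modulo $q$ to an element killed by $\rho$ and $\chi$. So we may assume that $\xi$ is nonzero on a conjugate of the first handle. Do the same for $\xi'$ with the second handle; that push preserves the normal closure of $a_1,b_1,b_2$. Now $\xi$ and $\xi'$ each define a nonzero homomorphism on $\Z^4=\langle a_1,b_1,a_2,b_2\rangle$, perhaps on different lifts.

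Change symplectic basis so that both are nonzero on $a_1$. If both vanish on the second handle, replace $(a_2,b_1)$ by $(a_2+a_1,b_1-b_2)$. Now one is nonzero on the first handle and the other on the second. Pushing the whole second handle around a loop, which is a Torelli map, brings these to the same lift. A last change of basis makes both nonzero on $v$. This proves the claim.

The conclusion of the claim depends only on the image of $\psi$ in a finite quotient. So by Step 3 we can append a $Y$--chain, and choose a lift, with $\xi(v_j)\xi'(v_j)\neq0$. The pairs $([\xi],[\xi'])$ are the points of a scheme of finite type over $\Z$, and those with $\xi(v_j)\xi'(v_j)=0$ for all $j$ in the current batch form a closed subset. If it is nonempty it has a point over a finite field, which we can remove. By Noetherian induction the batch is completed after finitely many steps. We repeat this $s$ times.
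\end{proof}

\subsection*{Killing the homology}

From Lemma \ref{ambient} take two \emph{stretches}, each of $2(g+2d+1)$ batches, with one copy $Y_*$ between them and another copy $Y_{**}$ after them. Number the copies in the stretches $1,\dots,n$. From now on $B,H_1,H_2$ are the marked parts of $Y_*$. For $\mathbf a\in\Lambda_0^n$, let $M_{\mathbf a}$ be obtained by refilling each $Y_j$ so as to induce $\tau(v,a_j)$ in its model.

\begin{lem}\label{sieve}
For some $\mathbf a$, the map $\Ho_1(B;\Lambda)\to\Ho_1(M_{\mathbf a}-H_1-H_2;\Lambda)$ is onto.
\end{lem}

\begin{proof}
Treat the $a_j$ as variables, and let $\mathcal B\subset\operatorname{Spec}\Lambda[a_1,\dots,a_n]$ be the support of the cokernel. We first show that its fibers over $\operatorname{Spec}\Lambda$ have dimension at most $n-3$.

Fix a map from $\Lambda$ to an algebraically closed field $k$. We have $\cH\cong\Lambda^{2g-2}\oplus\Z$, with nonsingular pairing on the first summand. So the functionals $x^*=\pair{\cdot}{x}\colon\cH\to k$ span a space of dimension $2g-2$. A functional on the cokernel is determined by its restrictions $z\colon\cH\to k$ to the levels, and these satisfy the following rules.

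\begin{itemize}
\item At each end, $z$ lies in the $(g-1)$--dimensional space of functionals which extend over $V_\pm$.
\item At $Y_j$, $z$ changes by $y_jv_j^*$, where $y_j=\pm a_jz(v_j)$.
\item At $Y_*$, $z$ vanishes on $\Ho_1(B;\Lambda)$. It changes by a combination of the $2d$ functionals dual to the cores of $H_1$ and $H_2$.
\end{itemize}

Given a nonzero solution, let $J=\{j:z(v_j)\neq0\}$. The initial value, the change at $Y_*$ and the $y_j$ for $j\in J$ are $g-1+2d+|J|$ unknowns. They satisfy linear equations independent of $\mathbf a$: those at $B$ and $V_+$, and $z(v_j)=0$ for $j\notin J$. The solution, up to scale, determines $a_j$ for $j\in J$. So it is enough to show that these equations have rank at least $g+2d+1$.

In each stretch, $z$ is either zero throughout or nonzero throughout. In the second case $J$ meets every batch, by Lemma \ref{ambient}(b). Suppose that in no batch of such a stretch do the $v_j^*$, $j\in J$, span $2g-2$ dimensions. Then in each batch some $\xi'\neq0$ kills these $v_j$. By Lemma \ref{ambient}(b), no nonzero functional kills the remaining $v_i$ of that batch. For each odd batch choose $j\in J$ in it, and $i\notin J$ in the next batch with $v_j^*(v_i)\neq0$. The equations $z(v_i)=0$ are triangular in these $y_j$, and there are $g+2d+1$ of them.

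Otherwise the $v_j^*$, $j\in J$, span $2g-2$ dimensions in each stretch where $z\neq0$. If there is only one such stretch, the equations force $z=0$ in the other, and have rank at least $2g-2$. If there are two, the equations at $V_+$ have rank at least $g-1$ in the $y_j$ of the second. The module $\Ho_1(B;\Lambda)$ is a summand of $\Ho_1(F;\Lambda)$ of rank $\mathrm{genus}(B)-1$, and the pairing on $F$ has nullity one. So the equations at $B$ have rank at least $2d+2$ in the $y_j$ of the first stretch. This proves the bound on fibers, and hence $\dim\mathcal B\leq n-1$.

We now specialize the variables one at a time, in the manner of Bass's stable range theorem \cite{Ba}. Each $a_j$ enters a presentation of the cokernel through a matrix of rank one, so $\mathcal B$ is defined by minors which are affine in each variable. It suffices to find $a\in\Lambda_0$ such that no $(n-1)$--dimensional component lies in $\{a_n=a\}$. For then the same hypotheses hold with $n-1$ variables, and at the end $\mathcal B$ is empty.

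A component which does not lie over a closed point excludes at most a coset of infinite index in $\Lambda_0$. One which lies over a closed point, and excludes a value, is a hyperplane $a_n=\text{constant}$ in the fiber. There is at most one in each fiber, since two would force the whole fiber into $\mathcal B$. Over a maximal ideal of $\Lambda_0$ there are at most two closed points, and if there are two, its residue field contains an element $t\neq t^{-1}$ and so has at least four elements. Thus some residue is always permitted. The Chinese remainder theorem gives a permitted coset of finite index, and this is not covered by finitely many cosets of infinite index.
\end{proof}

Fix this $\mathbf a$. Let $E=M_{\mathbf a}-B$, with boundary $T$. Since $\Ho_i(E,T;\Lambda)=0$ for $i\leq1$, duality shows that the $\Lambda$--chain complex of $E$ is equivalent to a projective complex of length one. As $\Z$ has projective dimension one, $\Ho_1(E;\Lambda)$ is projective. It is therefore free \cite{Sw}, of rank $\mathrm{genus}(T)-1$. Now $\Ho_1(T;\Lambda)=\Ho_1(T_0;\Lambda)\oplus\Z\mu$, and the torsion class $\mu$ dies in $E$. So the kernel $\cL$ of $\Ho_1(T_0;\Lambda)\to\Ho_1(E;\Lambda)$ is a Lagrangian summand of a nonsingular even form.

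Let $m_i,l_i$ and $m_i',l_i'$ be meridians and longitudes of $H_1$ and $H_2$. By Lemma \ref{sieve}, each is homologous in $E-H_1-H_2$, modulo $\mu$, to a class in $\Ho_1(T_0;\Lambda)$, and these classes have the same intersection numbers up to one overall sign. The meridians give elements of $\cL$. The classes $l_i-m_i'$ and $l_i'-m_i$ give an isotropic family dual to them, which we extend to a Lagrangian complement $\cL'$ of $\cL$. Choose bases $z_i$ of $\cL$ and $z_i'$ of $\cL'$ with $\pair{z_i}{z_j'}=\delta_{ij}$. The classes $z_i'-z_i$ are isotropic and mutually orthogonal, and
\[ \phi=\prod_i\tau(z_i'-z_i,1) \]
carries $\cL$ to $\cL'$.

Double $E$ along $T$. In the first half only, refill $Y_*$ so as to twist the gluing in its model by $\phi$, and call the result $M'$. The second half now kills $\cL'$ in the first. By Mayer--Vietoris, $\Ho_1(M';\Lambda)=0$, and $l_i=m_i'$ and $l_i'=m_i$ in $\Ho_1(M'-H_1-H_2;\Lambda)$.

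Geometrically, $M'$ is obtained from $M$ and its mirror image by inserting $K$--quasiconformal deformations of the manifolds of Lemma \ref{inner}(c), and one Fuchsian manifold $T\times\mathbb{R}$. The slabs give the counting hypothesis of Lemma \ref{glue}(b). So $M'$ is hyperbolic and $\chi$--thick.

Finally drill $\alpha_1,\alpha_2,\alpha_3$ from $Y_{**}$, and fill with twists $n,-n,n$ for a new large integer $n$, to get $M'(n)$. In the model these curves lie on concentric tori about a knot $\alpha$ with $\chi(\alpha)=1$, so the operation is a Dehn surgery on $\alpha$. Passing inward across $n$ twists on a curve $c$ replaces $\chi$ by $\chi+n\chi(c)(c\cdot{-})$. Starting from $\chi(\alpha)=\chi(\alpha+\mu)=1$, we find the values
\[ 1,\qquad 1+n,\qquad 1+n+n^2 \]
on the three cores, and finally the value $p=n^3+n$ on $\mu$. So $\chi$ modulo $p$ extends over $M'(n)$. Let $\Sigma$ be the associated $p$--fold cyclic cover.

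Each core has order at least $p/2$ in $\Z/p$, and length comparable to $n^{-2}$ \cite{NZ}. So the lengths of their lifts tend to infinity. The other geodesics shorter than $L/K$ come from finitely many geodesics of $M'$. These lie outside $Y_{**}$ or in its other marked parts, where the extension agrees with $\chi$. They are therefore nonzero modulo $p$ for large $n$, and $\Sigma$ has systole at least $L/K$.

Since $\Ho_1(M';\Lambda)=0$, the $p$--fold cyclic cover of $M'$ has first homology $\Z$, generated in the model by the lift $\tilde\alpha$. A closed surface dual to $\chi$ can be chosen to miss $H_1\cup H_2$. Its lift shows that the meridian of $\tilde\alpha$ is null-homologous in the complement of $\tilde\alpha$ and the lifts of $H_1\cup H_2$. The filling slope runs once along $\tilde\alpha$, so $\Sigma$ is an integral homology sphere. The relations $l_i=m_i'$ and $l_i'=m_i$ persist for one pair of lifts of $H_1,H_2$, whose complement is therefore a homology cylinder. By the choice of $\epsilon$ and $w_1$, these lifts have the required geometry. This proves Theorem \ref{cyl}.

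\section{Theorem \ref{main}}\label{sec3}

We know nothing about the homology cobordism classes of the manifolds just constructed. We therefore use each piece together with its mirror image, relying on the following standard observation (see \cite{GL}).

\begin{fact}
Let $C$ be a compact oriented $3$--manifold whose boundary is the union of surfaces $A$ and $A'$ along their common boundary. Suppose $A\to C$ is a homology isomorphism. Then $C\cup_{A'}\bar C$ is homology cobordant, relative to its boundary, to $A\times I$.
\end{fact}

The cobordism is $C\times I$. Both inclusions are homology isomorphisms, because $\Ho_*(C,A')=0$ by duality.

The plan is to find a twisted double which is homology cobordant to $N$, and to break the twisting into many small steps. Doubled homology cylinders keep the steps apart geometrically and do not change the cobordism class.

Fix $L$, large compared with $R$ and $K$. The manifold $N$ has an open book with planar page \cite[Section 10K]{Ro}, say with $k+1\geq3$ boundary components. Let $\Pi$ be a right-angled hyperbolic $(2k+2)$--gon with dihedral symmetry whose alternate sides are very short. Glue copies of $\Pi$ along their long sides, following a connected $(k+1)$--valent graph of very large girth, to get an oriented surface $F$ with geodesic boundary. Let $X$ be its double, regarded as the boundary of $F\times I$. The common perpendicular of two short sides of a polygon doubles to a simple closed geodesic of $X$, which we call a \emph{standard meridian}.

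If the short sides are short enough, and then the girth large enough, $X$ has systole at least $L$ and each standard meridian has an embedded collar of width $L$. To see this, note that $\Pi$ approaches an ideal polygon. So in the universal cover of $F$ the boundary lines are far apart, and each of our perpendiculars is far from all but the two lines it joins. Hence a geodesic of length $2L$ in $X$ crosses $\partial F$ at most once. Large girth makes the closed geodesics of $F$ long and separates the lifts of each perpendicular. Folding $X$ onto $F$ now rules out both short closed geodesics and short essential arcs from a standard meridian to itself.

Choose a leaf of a spanning tree of the graph. The corresponding polygon doubles to a sphere $A_0$ with $k+1$ holes, which we identify with the page. The standard meridians in $A_0$ are the curves enclosing consecutive holes, and their twists generate its mapping class group relative to the boundary. The edges outside the tree give a cut system of $F\times I$, and $k$ of its curves lie in $\partial A_0$. Join annuli about its other curves by bands to the last boundary component of $A_0$, obtaining a planar surface $A\subset X$. Let $\psi$ be the monodromy of $N$ on $A_0$, composed with one twist in each annulus. Then $(A,\psi)$ is a stabilization of the given open book, and $\psi$ is a product of twists about standard meridians.

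Perform each of these twists by Fenchel--Nielsen steps of length at most one. This gives marked hyperbolic surfaces
\[ X=X_0,\ X_1,\ \dots,\ X_s=\psi X. \]
Because of the collars, consecutive surfaces are $K$--quasiconformal and each has systole at least $L$. Up to twists which extend over $F\times I$, each $X_j$ differs from $X$ by a partial twist about one standard meridian. So the Schottky structure $H^j$ on $F\times I$ with conformal boundary $X_j$ is a deformation of the Fuchsian structure with dilatation bounded in terms of $\Pi$ alone. If the girth was large enough, every $H^j$ has systole at least $L$.

Apply Theorem \ref{cyl} to $H^0,\dots,H^{s-1}$, with $w$ so large that Lemma \ref{glue}(b) holds for their $K$--quasiconformal deformations with $m=4s$. Call the resulting homology spheres $\Sigma_j$. Let $E$ be the complement in $\Sigma_0$ of its first handlebody. For $j\geq1$, let $C_j$ be the homology cylinder in $\Sigma_j$, and let $D_j$ be its double along the second boundary component. Using the markings, form
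\[ M=E\cup D_1\cup\dots\cup D_{s-1}\cup\bar E, \]
where the boundary of $\bar E$ is marked as $X_s$.

This manifold is obtained from the $\Sigma_j$ and their mirror images as in Lemma \ref{glue}(b). In the middle of each $D_j$ we insert a Fuchsian manifold, and between consecutive pieces a quasi-Fuchsian one. Each is a $K$--quasiconformal deformation of the Fuchsian manifold of some $X_j$. So $M$ is hyperbolic with systole at least $L/K$, which exceeds $2R$ when $L$ is large.

By the Fact, deleting the $D_j$ does not change the homology cobordism class. Thus $M$ is homology cobordant to the twisted double $E\cup_\psi\bar E$. Since $\Sigma_0$ is a homology sphere, the cut system is a basis of $\Ho_1(E)$, and $A\to E$ is a homology isomorphism. Let $A'$ be the complement of $A$ in $X$. The twisted double is obtained from $E\cup_{A'}\bar E$ by gluing the two copies of $A$ in its boundary by $\psi$. By the Fact again, we may replace $E\cup_{A'}\bar E$ by $A\times I$. The result is the open book $(A,\psi)$, which is $N$. This proves Theorem \ref{main}.

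\begin{remark}
The middle surface of each $D_j$ is totally geodesic for the interpolated metric, which is $C^2$--close to the hyperbolic one. So $M$ may be taken to contain closed embedded surfaces with arbitrarily small principal curvatures, like the knot complements of Leininger \cite{Le}.
\end{remark}

\section{Further directions}

Our surfaces are only nearly geodesic. The totally geodesic surfaces of \cite{De}, and those found in knot complements by DeBlois--Gharagozlou--Hoffman \cite{DGH}, come from exact gluings, and Lemma \ref{glue} does not preserve exactness.

\begin{ques}
Can the manifolds of Theorem \ref{main} be chosen to contain a closed embedded totally geodesic surface?
\end{ques}

Ruberman \cite{Ru} showed that the cobordisms in Myers's theorem can be made invertible, and then the hyperbolic manifold maps onto $N$ with degree one. We have not proved this here, since we control only the homology of the cylinders $C_j$ and not their fundamental groups. For the same reason, the homology balls that we obtain for $N=S^3$ need not be contractible.

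\begin{ques}
Do hyperbolic $3$--manifolds of arbitrarily large injectivity radius embed smoothly in $S^4$, or bound smooth contractible $4$--manifolds?
\end{ques}

\end{document}
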